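\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SK}{\mathrm{SK}_k}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathbf E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Sup-norms of Saito--Kurokawa lifts]{Saito--Kurokawa lifts, central $L$-values and an asymptotic formula for the sup-norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sup-norm, Bergman kernel, Saito--Kurokawa lifts, quadratic twists, theta lifts}
\subjclass[2020]{Primary 11F46, 11F67; Secondary 11F27, 11F30, 11F37}

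\begin{document}

\begin{abstract}
We prove an unconditional formula, with a power saving error term, for the sup-norm of every $L^2$-normalised Saito--Kurokawa eigenform $F$ of weight $k$, in terms of central values of quadratic twists. It gives $\|F\|_\infty\ll k^{11/12+\epsilon}$, where the previous exponent was $5/4$.

We deduce asymptotic formulae of order $k^{5/2}$ for the supremum of the Bergman kernel of the space of lifts, and for the larger quantity $\sum_F\|F\|_\infty^2$. We also show that $\|F\|_\infty=k^{3/4}(\log k)^{-1/12+o(1)}$ for almost all $F$. Thus the sup-norm conjecture holds for a set of lifts of density one.
\end{abstract}
\maketitle

\section{Introduction}

This article is about the sup-norm problem for Siegel cusp forms of degree two and large even weight $k$. Let $\SK$ be the space of Saito--Kurokawa lifts (SK lifts) on $\mathrm{Sp}_2(\mathbb Z)$, and let $B_{2k-2}$ be the set of normalised Hecke eigenforms in $S_{2k-2}(\mathrm{SL}_2(\mathbb Z))$. The $L^2$-normalised lifts $F_f$, $f\in B_{2k-2}$, form an orthonormal basis of $\SK$. For $Z=X+iY$ in the Siegel half-space put
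\[
\widetilde F(Z)=\det(Y)^{k/2}F(Z),\qquad \|F\|_\infty=\sup_Z|\widetilde F(Z)|,\qquad \sup(\SK)=\sup_Z\sum_{f\in B_{2k-2}}|\widetilde F_f(Z)|^2 .
\]
The sup-norm conjecture of Das and Krishna \cite{DK} predicts in this case that
\begin{equation}\label{conj}
\|F_f\|_\infty\ll_\epsilon k^{3/4+\epsilon}.
\end{equation}
Its analogue in degree one is a theorem of Xia \cite{Xia}. Blomer \cite{Blo} deduced \eqref{conj} from the generalised Lindel\"of hypothesis, and showed that the exponent cannot be lowered. Unconditionally, Anamby and Das \cite[Theorem 1.1]{AD} proved
\begin{equation}\label{AD}
k^{5/2}\ll\sup(\SK)\ll_\epsilon k^{5/2+\epsilon};
\end{equation}
see \cite{AD2} for the level aspect. This gives $\|F_f\|_\infty\ll k^{5/4+\epsilon}$, which to our knowledge is the best individual bound in the literature. Since the supremum in \eqref{AD} is outside the sum, it does not yield \eqref{conj} even for a typical $f$.

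Our main result evaluates each $\|F_f\|_\infty$. Throughout, $D$ denotes a negative fundamental discriminant, and $L$-functions and Hecke eigenvalues $\lambda_f(n)$ are analytically normalised. Put $L_D(f)=L(1/2,f\otimes\chi_D)\ge0$ and
\[
X_D(f)=\frac{\kappa_D(f)^2\,L_D(f)}{|D|^{3/2}L(3/2,f)L(1,\sym f)},\qquad
\kappa_D(f)=\max\Big(1,\ \frac12+\frac{\lambda_f(2)}{2^{3/2}}-\frac{\chi_D(2)}4\Big).
\]
Note that $1\le\kappa_D(f)<3/2$.

\begin{thm}\label{main}
For all even $k$ and all $f\in B_{2k-2}$,
\[
\|F_f\|_\infty^2=\frac3{\sqrt\pi}\,k^{3/2}\max_DX_D(f)+O\big(k^{3/2-1/38}\big),
\]
with an absolute implied constant.
\end{thm}

\begin{cor}\label{cor}
We have
\[
\sum_{f\in B_{2k-2}}\|F_f\|_\infty^6\ll_\epsilon k^{11/2+\epsilon},\qquad\text{and in particular}\qquad \|F_f\|_\infty\ll_\epsilon k^{11/12+\epsilon}.
\]
Moreover, for $\theta\ge0$ and any family of forms $f$, the bound $\|F_f\|_\infty\ll_\epsilon k^{3/4+\theta/2+\epsilon}$ holds if and only if $L_D(f)\ll_\epsilon k^{\theta+\epsilon}|D|^{3/2}$ uniformly in $D$.
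\end{cor}

The exponent $11/2$ is optimal, by \eqref{AD} and H\"older's inequality. For comparison, \cite[\S8]{AD} obtains the exponents $15/2-2\delta$ (with the supremum outside the sum) and $5/4-\delta/3$ under the hypothesis $\sum_fL_D(f)^3\ll k^{1+\epsilon}|D|^{1-\delta+\epsilon}$. Corollary \ref{cor} gives unconditionally what that hypothesis gives in the extreme case $\delta=1$.

Next we replace \eqref{AD} by an asymptotic formula, and move the supremum inside the sum.

\begin{thm}\label{average}
As $k\to\infty$ through even integers,
\[
\sup(\SK)\sim C_0k^{5/2},\qquad \sum_{f\in B_{2k-2}}\|F_f\|_\infty^2\sim C_1k^{5/2},
\]
where $C_0=\frac{2}{\sqrt3\,\pi^{5/2}}\prod_p(1-\chi_{-3}(p)p^{-2}+p^{-3})$, and $C_1>C_0$ is given in \eqref{C1}.
\end{thm}

The second sum is dominated by a sparse set of forms. The typical size is slightly smaller.

\begin{thm}\label{typical}
Fix $\epsilon>0$. As $k\to\infty$ through even integers, all but $o(k)$ of the $k/6+O(1)$ forms $f\in B_{2k-2}$ satisfy
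\[
k^{3/4}(\log k)^{-1/12-\epsilon}\le\|F_f\|_\infty\le k^{3/4}(\log k)^{-1/12+\epsilon}.
\]
\end{thm}

In particular, for almost all $f$ the conjecture \eqref{conj} is true and the main term in Theorem \ref{main} dominates the error.

Let us describe the method. As in \cite{Blo}, the Fourier expansion at $Z$ is concentrated on matrices whose discriminant has size $N\asymp k^2/\det Y$. If $N$ is a little less than $k^{1/2}$, at most one term survives, and this produces the main term. The work lies in proving $|\widetilde F(Z)|\ll k^{3/4-\delta}$ everywhere else. For $N$ up to slightly beyond $k$ we use the Weyl bound of Young \cite{You} and Petrow--Young \cite{PY1,PY2}, together with Steiner's sup-norm bound in half-integral weight \cite{Ste}. For $N$ up to $k^{23/12}$ we combine a mean square bound for the coefficients of a single form in short intervals with a count of pairs of matrices of equal determinant. In the bulk, where $N\asymp k^2$, absolute values in the Fourier expansion give only $k^{3/4+\epsilon}$ even on the Lindel\"of hypothesis. There we bound the $L^2$-norm of the theta kernel, an idea used for $\mathrm{GL}(2)$ by Khayutin and Steiner \cite{KhS}, and count lattice points by an argument modelled on Jarn\'ik's \cite{Jar}.

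The exponent $1/12$ has a heuristic explanation. With $H=\log\log k$, the numbers $\log L_D(f)$ should behave like independent Gaussians of mean $-H/2$ and variance $H$. The largest value of $\log(|D|^{-3/2}L_D(f))$ for $|D|\asymp e^{aH}$ is then about $(-\frac12+\sqrt{2a}-\frac32a)H$. This has its maximum $-H/6$ at $a=2/9$. The proof of the upper bound follows Radziwi\l\l\ and Soundararajan \cite{RS}, and the lower bound is a mollified second moment argument.

We close the introduction with two remarks on what remains open.

(i) We do not prove \eqref{conj} for every $f$. By Corollary \ref{cor} it is equivalent to the Lindel\"of bound $L_D(f)\ll k^\epsilon|D|^{3/2}$ in the weight aspect. Any exponent below $11/12$ would improve the Weyl bound $L_{-3}(f)\ll k^{1/3+\epsilon}$.

(ii) The error term in Theorem \ref{main} is presumably not optimal. The first obstacle to improving it is the exponent $3/7$ in \eqref{steiner}.

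\section{Notation and setting}

We may assume that $k$ is large. The number $\epsilon>0$ may change from line to line. A quantity is \emph{negligible} if it is $O_A(k^{-A})$ for every $A$. We write $e(x)=e^{2\pi ix}$ and $\tau=u+iv$, and $\mathcal F$ is the standard fundamental domain for $\mathrm{SL}_2(\mathbb Z)$. For $T=\smat n{r/2}{r/2}m$ with $n,r,m\in\mathbb Z$ we put $\Delta(T)=4nm-r^2$ and $\mathbf c(T)=\gcd(n,r,m)$. Except in section \ref{sec-theta}, $T$ is positive definite. We use Deligne's bound, and the standard estimates $L(3/2,f)\asymp1$ and $k^{-\epsilon}\ll L(1,\sym f)\ll k^\epsilon$, without comment.

\subsection{SK lifts}
Let $F=F_f$, normalised so that $|\widetilde F|^2\det(Y)^{-3}dX\,dY$ has integral $1$ over a fundamental domain. By \cite[\S\S5--6]{EZ} there is a Hecke eigenform $g=\sum c(\Delta)e(\Delta\tau)$ of weight $k-1/2$ in Kohnen's plus space such that $F$ has the Fourier coefficients
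\begin{equation}\label{maass}
a_F(T)=\sum_{d\mid\mathbf c(T)}d^{k-1}c(\Delta(T)/d^2).
\end{equation}
The functions $h_j=\sum_{\Delta\equiv-j\,(4)}c(\Delta)e(\Delta\tau/4)$, $j=0,1$, form a vector valued cusp form $h$, and $v^{k-1/2}|h|^2$ is $\mathrm{SL}_2(\mathbb Z)$-invariant. Put
\[
\langle g,g\rangle=\frac16\int_{\Gamma_0(4)\backslash\mathbb H}v^{k-5/2}|g|^2du\,dv,\qquad \|h\|^2=\int_{\mathcal F}v^{k-5/2}|h|^2du\,dv.
\]
The norm relations of \cite[\S5]{EZ} and Kohnen--Skoruppa \cite{KS} read\footnote{The numerical constant varies in the literature; \cite{AD} has $48$ in place of $24$. It affects only the leading constants in our theorems, and can be checked as follows. By \cite{KS}, the Fourier--Jacobi coefficients satisfy $\sum_m\|\phi_m\|^2m^{1-k-s}=\|\phi_1\|^2\zeta(s)\zeta(s+1)L(s+\frac12,f)/\zeta(2s+2)$. Taking the residue at $s=1$, the Rankin--Selberg method shows that the mean value of $|\widetilde F|^2$ is $15\pi^{-2}L(3/2,f)\Gamma(k)(4\pi)^{-k}$ times that of $v^ke^{-4\pi y^2/v}|\phi_1|^2$. The latter mean is $3\|h\|^2/2\pi$, and Siegel's fundamental domain has volume $\pi^3/270$.}
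\begin{equation}\label{norms}
\|h\|^2=2^{2k-1}\langle g,g\rangle,\qquad \langle g,g\rangle=\frac{24\pi^k}{\Gamma(k)L(3/2,f)} .
\end{equation}
The Kohnen--Zagier formula \cite{KZ}, with $\langle f,f\rangle$ expressed by $L(1,\sym f)$, is
\begin{equation}\label{KZ}
\frac{|c(|D|)|^2}{\langle g,g\rangle}=\frac{2\pi^2(4\pi|D|)^{k-3/2}}{\Gamma(k-1/2)}\frac{L_D(f)}{L(1,\sym f)}.
\end{equation}
Define $\rho$ by
\begin{equation}\label{rho}
c(\Delta)=(2\pi)^k\Big(\frac{6\sqrt\pi}{\Gamma(k)\Gamma(k-1/2)}\Big)^{1/2}\Delta^{k/2-3/4}\rho(\Delta).
\end{equation}
Then \eqref{norms}, \eqref{KZ} and the Hecke relations for $g$ give
\begin{equation}\label{rhoL}
|\rho(|D|)|^2=\frac{L_D(f)}{L(3/2,f)L(1,\sym f)},\qquad \rho(|D|j^2)=\rho(|D|)\beta_D(j),
\end{equation}
where $\beta_D(j)=\sum_{d\mid j}\mu(d)\chi_D(d)d^{-1/2}\lambda_f(j/d)$.

\subsection{Two quoted bounds}
The first is the cubic moment
\begin{equation}\label{cubic}
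\sum_{f\in B_{2k-2}}L_D(f)^3\ll(k|D|)^{1+\epsilon}\qquad(|D|\le k^{10}).
\end{equation}
For odd $D$ this is due to Young \cite{You}. In general it is the hybrid bound (1.8) of \cite[Theorem 1.5]{PY1}, whose restriction to cube-free conductors is removed by \cite{PY2} (see the remark added to the introduction of \cite{PY1}). Consequently
\begin{equation}\label{weyl}
\rho(\Delta)\ll(k\Delta)^{1/6+\epsilon}\qquad(\Delta\le k^{10}).
\end{equation}
For larger $\Delta$ the convexity bound $\rho(\Delta)\ll(k\Delta)^{1/4+\epsilon}$ will always suffice. In particular
\begin{equation}\label{tail}
X_D(f)+|D|^{-3/2}L_D(f)\ll k^{-1/20}\qquad(|D|>k^{1/3}),
\end{equation}
and $X_D(f)\to0$ as $|D|\to\infty$.

The second is Steiner's theorem \cite[Theorem 2]{Ste} for eigenforms in the plus space:
\begin{equation}\label{steiner}
\sup_\tau v^{k/2-1/4}|g(\tau)|\ll k^{3/7+\epsilon}\langle g,g\rangle^{1/2}.
\end{equation}

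\subsection{The Fourier expansion}
Let $w(t)=(te^{1-t})^{k/2}\le1$. Put $W_Y(T)=w(t_1)w(t_2)$, where $t_1,t_2$ are the eigenvalues of $4\pi TY/k$, and define $A_k>0$ by
\[
A_k^2=\frac{6\sqrt\pi\,(k/e)^{2k}}{\Gamma(k)\Gamma(k-1/2)}=\frac3{\sqrt\pi}k^{3/2}\big(1+O(k^{-1})\big).
\]
By \eqref{maass} and \eqref{rho},
\begin{equation}\label{FE}
\widetilde F(Z)=A_k\sum_Tb(T)W_Y(T)e(\tr TX),\qquad b(T)=\Delta(T)^{-3/4}\sum_{d\mid\mathbf c(T)}d^{1/2}\rho(\Delta(T)/d^2).
\end{equation}
Equivalently, $\widetilde F(Z)=\sum_{d\ge1}d^{-1}G(dZ)$, where
\begin{equation}\label{G}
G(Z)=\det(Y)^{k/2}\sum_Tc(\Delta(T))e(\tr TZ)=A_k\sum_T\frac{\rho(\Delta(T))}{\Delta(T)^{3/4}}W_Y(T)e(\tr TX).
\end{equation}

Call $Y=\smat{y_1}{y_3}{y_3}{y_2}$ \emph{reduced} if $2|y_3|\le y_1\le y_2$ and $y_1\ge\sqrt3/2$. This holds on Siegel's fundamental domain, and it passes from $Y$ to $dY$. In all upper bounds $Y$ is assumed to be reduced. Put
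\[
\eta=\frac{\log k}{\sqrt k},\qquad T_Y=\frac k{4\pi}Y^{-1}=\smat{n_0}{r_0/2}{r_0/2}{m_0},\qquad N=N(Y)=4\det T_Y=\frac{k^2}{4\pi^2\det Y}.
\]
Then $n_0\asymp k/y_1\ll k$, $m_0\asymp k/y_2$, $m_0\le n_0$ and $n_0m_0\asymp N\ll k^2$. Let $\T(Y)$ be the set of $T$ with $(1-\eta)T_Y\le T\le(1+\eta)T_Y$. Its elements satisfy
\begin{equation}\label{box}
|n-n_0|\le\eta n_0,\quad|m-m_0|\le\eta m_0,\quad|r-r_0|\le2\eta\sqrt{n_0m_0},\quad|\Delta(T)-N|\le3\eta N.
\end{equation}
If $|t-1|\ge\eta$, then $w(t)\le e^{-(\log k)^2/5}$. So for $dT\notin\T(Y)$ we have
\[
W_Y(dT)\le e^{-(\log k)^2/10}\,W_Y(dT)^{2/k}\ll e^{-(\log k)^2/10}e^{-d\tr(T)/k}.
\]
Hence the sum of the absolute values of all such terms, over $T$ and $d$, is negligible.

\begin{lem}\label{spacing}
If $dT,d'T'\in\T(Y)$ and $T,T'$ are not proportional, then $\Delta(T)\Delta(T')\ge(3\eta)^{-2}$. If $N\le N_0:=1/(10\eta)$, then $\T(Y)$ has at most one element.
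\end{lem}

\begin{proof}
Write $\Delta=\Delta(T)$ and $\Delta'=\Delta(T')$. The eigenvalues $\alpha_1>\alpha_2$ of $T^{-1}T'$ satisfy $\alpha_1/\alpha_2\le(1+\eta)^2/(1-\eta)^2$. The number $J=\frac12\Delta(\alpha_1+\alpha_2)=2(nm'+n'm)-rr'$ is an integer, so
\[
1\le J^2-\Delta\Delta'=\Delta\Delta'\frac{(\alpha_1-\alpha_2)^2}{4\alpha_1\alpha_2}\le9\eta^2\Delta\Delta'.
\]
If $N\le N_0$, any two elements of $\T(Y)$ are therefore proportional. By \eqref{box} they have the same determinant, so they are equal.
\end{proof}

\section{Bounds from the Fourier expansion}

\subsection{High in the cusp}

\begin{lem}\label{high}
We have
\begin{align}
G(Z)&\ll k^\epsilon\big(k^{11/12}N^{-7/12}+(kN)^{5/12}\big)&&(1\le N\le k),\label{I}\\
G(Z)&\ll k^{13/14+\epsilon}N^{-1/4}(1+N/k)&&(N\ge1).\label{II}
\end{align}
\end{lem}

\begin{proof}
If $\T(Y)\neq\emptyset$, then $m_0\gg1$ and so $n_0\ll N$. For $N\le k$, \eqref{box} then gives $\#\T(Y)\ll k^\epsilon(1+Nk^{-1/2})$. By \eqref{weyl}, each of these terms of \eqref{G} is $O(k^{11/12+\epsilon}N^{-7/12})$. This proves \eqref{I}.

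For \eqref{II} we keep the $O(k^\epsilon(1+N/k))$ pairs $(m,r)$ allowed by \eqref{box}, and for each of them we sum over all $n$. Write $Z=\smat\tau zz{\tau'}$. The sum over $n$ equals
\[
\det(Y)^{k/2}\,e\Big(\frac{r^2\tau}{4m}+rz+m\tau'\Big)\frac1{4m}\sum_{j\bmod4m}e\Big(\frac{jr^2}{4m}\Big)g\Big(\frac{\tau+j}{4m}\Big).
\]
The first exponential has modulus at most $e^{-2\pi mt}$, where $t=\det(Y)/y_1$. By \eqref{steiner} the expression is
\[
\ll k^{3/7+\epsilon}\langle g,g\rangle^{1/2}(y_1/m)^{1/4}(4mt)^{k/2}e^{-2\pi mt}.
\]
Now $(4mt)^{k/2}e^{-2\pi mt}\le(k/\pi e)^{k/2}$, $\langle g,g\rangle\asymp k^{1/2}(\pi e/k)^k$ and $y_1/m\asymp k/N$. So each pair contributes $O(k^{13/14+\epsilon}N^{-1/4})$.
\end{proof}

\subsection{The intermediate region}
We first adapt to short intervals the classical way of bounding Fourier coefficients by covering a strip with fundamental domains.

\begin{lem}\label{short}
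If $k\le N\ll k^2$, then $\sum_{|\Delta-N|\le3\eta N}|\rho(\Delta)|^2\ll k^\epsilon(kN)^{1/2}$.
\end{lem}

\begin{proof}
The invariant function $\Psi=v^{k-1/2}|h|^2/\|h\|^2$ has mass $1$ on $\mathcal F$. By \eqref{norms} and \eqref{rho},
\begin{equation}\label{horo}
\int_0^1\Psi(u+iv)\,du=\frac{\pi^2L(3/2,f)}{2\Gamma(k-1/2)}\sum_\Delta|\rho(\Delta)|^2\,v\,(\pi\Delta v)^{k-3/2}e^{-\pi\Delta v}.
\end{equation}
Using \eqref{horo} for $v>\sqrt k$, where the terms with $\Delta>\sqrt k$ are negligible, and then \eqref{weyl}, we get
\begin{equation}\label{mass}
\int_{\mathcal F}v^{1/2}\Psi\,\frac{du\,dv}{v^2}\ll k^{1/4}+k^{-1/2}\sum_{\Delta\le\sqrt k}\frac{|\rho(\Delta)|^2}{\Delta^{1/2}}\ll k^{1/4+\epsilon}.
\end{equation}

Let $R=(N/k)^{1/2}\ll k^{1/2}$ and $I=(\pi R^2)^{-1}[1-5\eta,1+5\eta]$. If $|\Delta-N|\le3\eta N$, then $\pi\Delta I\supset[k-\eta k,k+\eta k]$. Integrating \eqref{horo} over $I$ against $dv/v^2$ therefore gives
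\begin{equation}\label{cover}
\sum_{|\Delta-N|\le3\eta N}|\rho(\Delta)|^2\ll k\int_{\mathcal F}\mathcal N(\tau)\Psi(\tau)\frac{du\,dv}{v^2},
\end{equation}
where $\mathcal N(\tau)$ counts the coprime pairs $(c,d)$ with $v/|c\tau+d|^2\in I$.

Such a pair satisfies $|(cu+d)^2+c^2v^2-S|\le E$, where $S=\pi R^2v$ and $E=6\eta S$. Thus $|c|\le2\sqrt S/v\ll R$. For given $c\ge0$ the number of $d$ is
\[
\ll1+\min\big(E^{1/2},\,E|S-c^2v^2|^{-1/2}\big).
\]
We use the first bound for the two $c$ nearest to $\sqrt S/v$. For the others we use the second, with $|S-c^2v^2|\ge v\sqrt S\,|c-\sqrt S/v|$. This yields
\[
\mathcal N(\tau)\ll R+E^{1/2}+E/v\ll k^\epsilon R\,(1+k^{-1/4}v^{1/2}).
\]
By \eqref{mass}, the right side of \eqref{cover} is $O(k^{1+\epsilon}R)$.
\end{proof}

\begin{lem}\label{pairs}
If $N\ge k$, the number of pairs $T,T'\in\T(Y)$ with $\Delta(T)=\Delta(T')$ is $\ll k^\epsilon(N^{1/2}+(N/k)^{3/2})$.
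\end{lem}

\begin{proof}
Put $P_1=\eta n_0$, $P_2=\eta m_0$ and $P=(P_1P_2)^{1/2}\gg1$, so that $P_2\le P\le P_1\ll k^{1/2+\epsilon}$. It suffices to prove the bound $k^\epsilon(P_1P+P^3)$.

Let $(\alpha,\beta,\gamma)=(n-n',r-r',m-m')$ and $(n^+,r^+,m^+)=(n+n',r+r',m+m')$. The condition is
\begin{equation}\label{lin}
2\alpha m^++2\gamma n^+=\beta r^+ .
\end{equation}
By \eqref{box} it implies $4\alpha m_0+4\gamma n_0-2\beta r_0\ll\eta^2n_0m_0$. Since $\eta^2n_0\ll k^\epsilon$, there are $O(k^\epsilon)$ values of $\alpha$ for each $(\beta,\gamma)$.

Suppose $\gamma\ne0$, so that $1\le|\gamma|\ll P_2\le P$. Given $\alpha,\beta,\gamma,m^+$, equation \eqref{lin} fixes $r^+$ modulo $\gamma/(\beta,\gamma)$, and $r^+$ determines $n^+$. The number of such pairs is
\[
\ll k^\epsilon P_2\sum_{1\le\gamma\ll P}\ \sum_{|\beta|\ll P}\frac{P\,(\beta,\gamma)}\gamma\ll k^\epsilon P^3.
\]
If $\gamma=0\ne\beta$, then $\alpha,\beta,m^+$ determine $r^+$, which leaves $O(k^\epsilon P(1+P_2)P_1)$ pairs. If $\beta=\gamma=0$, then $T=T'$, and the same bound holds by \eqref{box}.
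\end{proof}

\begin{prop}\label{fourier}
If $N_0\le N\le k^{23/12}$, then $\widetilde F(Z)\ll k^{165/224+\epsilon}$.
\end{prop}

\begin{proof}
Group the terms of \eqref{G} by the value of $\Delta(T)$. The Cauchy--Schwarz inequality and Lemmas \ref{short} and \ref{pairs} give
\begin{equation}\label{III}
G(Z)\ll k^\epsilon\big(kN^{-1/4}+(kN)^{1/4}\big)\qquad(N\ge k).
\end{equation}
Use \eqref{I} for $k^{1/3}\le N\le k^{43/56}$, \eqref{II} for $k^{43/56}\le N\le k^{15/14}$, and \eqref{III} for $k^{15/14}\le N\le k^{23/12}$. In each range the bound is largest at an endpoint. The exponents at the four endpoints are $\frac{13}{18},\frac{165}{224},\frac{41}{56},\frac{35}{48}$, of which the second is the largest. As $N(dY)=N/d^2$, the terms $d^{-1}G(dZ)$ with $N/d^2\ge k^{1/3}$ contribute $O(k^{165/224+\epsilon})$.

There remain the pairs $(d,T)$ with $dT\in\T(Y)$ and $N/d^2<k^{1/3}$. Here $\Delta(T)\le2k^{1/3}$, so by Lemma \ref{spacing} all these $T$ are multiples $jT_0$ of one primitive matrix. By \eqref{box}, $dj$ lies in an interval of length $O(\eta\sqrt N)$. So there are $O(k^\epsilon(1+\eta\sqrt N))$ pairs. By \eqref{weyl} each contributes
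\[
\ll k^{11/12+\epsilon}d^{-1}\Delta(T)^{-1/2}\ll k^{11/12+\epsilon}N^{-1/2}.
\]
Since $N\ge N_0$, the total is $O(k^{2/3+\epsilon})$.
\end{proof}

\section{Bounds from the theta kernel}\label{sec-theta}

\subsection{The kernel}
Let $\mathcal M$ be the lattice of triples $\ba=(a,c,T)$, where $a,c\in\mathbb Z$ and $T$ is any half-integral symmetric matrix. It carries the form $Q(\ba)=\det T-ac$ of signature $(2,3)$. Its dual is the sublattice where $r$ is even, and there $Q$ is integral. Put
\[
p(\ba)=\frac{c\det Z+\tr(TZ)+a}{2\sqrt{\det Y}},\qquad q(\ba)=|p(\ba)|^2-Q(\ba),\qquad\|\ba\|^2=|p(\ba)|^2+q(\ba).
\]
With $X^*$ the adjugate of $X$, introduce the coordinates
\[
a_1=\frac{a+\tr(TX)+c\det X}{\sqrt{\det Y}},\qquad c_1=c\sqrt{\det Y},\qquad T_1=\smat{n_1}{r_1/2}{r_1/2}{m_1}=\frac{Y^{1/2}(T+cX^*)Y^{1/2}}{\sqrt{\det Y}}.
\]
Then $Q=\det T_1-a_1c_1$ and $2p=a_1-c_1+i\tr T_1$, so that
\[
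4q=(a_1+c_1)^2+(n_1-m_1)^2+r_1^2,\qquad 2\|\ba\|^2=a_1^2+c_1^2+\tr(T_1^2).
\]
For $j=0,1$ define
\[
\Theta_j(\tau)=\sum_{\ba\in\mathcal M,\ r\equiv j\,(2)}p(\ba)^k\,e(Q(\ba)u)\,e^{-2\pi v\|\ba\|^2}.
\]
The SK lift is a theta lift (Oda \cite{Oda}; we use Borcherds' form \cite[Theorem 14.3]{Bor}, whose Fourier expansion is \eqref{maass}):
\begin{equation}\label{theta}
\int_{\mathcal F}(h_0\overline{\Theta_0}+h_1\overline{\Theta_1})\,v^{k-1}du\,dv=2i^k\widetilde F(Z).
\end{equation}
For the constant, note that the integral unfolds to $\Gamma(k)(4\pi)^{-k}\sum c(\Delta(T))\,p(a,0,T)^{-k}$, summed over $a\in\mathbb Z$ and definite $T$. Lipschitz's formula turns this into the right side.

\subsection{Counting lattice points}

\begin{lem}\label{slab}
Let $\ell\ge1$ and $x\ge0$. Then
\[
\#\{\ba:\|\ba\|\le\ell\}\ll\ell^5\det Y,\qquad\#\{\ba:|p(\ba)|^2\le x,\ q(\ba)\le\ell\}\ll\ell^{3/2}(x+\det Y).
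\]
\end{lem}

\begin{proof}
We have $c\ll\|\ba\|$ and $a+\tr(TX)+c\det X\ll\|\ba\|\sqrt{\det Y}$. The $(1,1)$ entry of $T+cX^*$ is $O(\|\ba\|\sqrt{y_2/y_1})$, and its other entries are $O(\|\ba\|)$. Choosing $c,T,a$ in turn gives the first bound, since $y_2\ll\det Y$. The same inequalities show that $\|\ba\|^2\gg1/\det Y$ for $\ba\ne0$.

For the second bound we may assume $x\ge\det Y$. Fix a small absolute $\delta>0$. Majorise the region by a non-negative Schwartz function of integral $O(x\ell^{3/2})$ whose Fourier transform, taken with respect to the bilinear form of $Q$, is supported in $|p|^2\le\delta/x$, $q\le\delta$. A dual lattice vector $\bb$ in this support has $|Q(\bb)|<1$, hence $Q(\bb)=0$. Then $\|\bb\|^2=2|p(\bb)|^2\le2\delta/\det Y$, so $\bb=0$. The claim follows by Poisson summation.
\end{proof}

\begin{lem}\label{jarnik}
Let $\ell=(\log k)^2$ and $\Delta\ge1$. The number $M(\Delta)$ of $\ba\in\mathcal M$ with $4Q(\ba)=\Delta$ and $q(\ba)\le\ell$ satisfies $M(\Delta)\ll k^\epsilon\det Y\,(\Delta^{1/3}+\det Y)$.
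\end{lem}

\begin{proof}
The points $p(\ba)$ lie in the annulus $\Delta/4\le|p|^2\le\Delta/4+\ell$. Choose a maximal subset $\mathcal S$ of the vectors whose images under $p$ are at mutual distance at least $\ell$, and let $s=\#\mathcal S$. By Lemma \ref{slab}, $M(\Delta)\ll s\ell^5\det Y$. We may assume $s\ge2$.

A given $\bb\ne0$ is a difference of two elements of $\mathcal S$ in $O(1)$ ways. Indeed, let $\ba,\ba+\bb\in\mathcal S$. After a rotation of the plane, $p(\bb)=t\ge\ell$ and $p(\ba)=x+iy$. Then $2xt+t^2\ll\ell$, so $x=-t/2+O(\ell/t)$ and $y^2=(\Delta-t^2)/4+O(\ell)$. This confines $p(\ba)$ to two discs of radius $O(\sqrt\ell)$.

Order $\mathcal S$ by the argument of $p$. The $s-1$ consecutive differences $\bb$ satisfy $q(\bb)\le4\ell$ and $\sum|p(\bb)|\le\pi\sqrt\Delta+2s\sqrt\ell$. So at least half of them have $|p(\bb)|^2\ll\Delta/s^2+\ell$. By Lemma \ref{slab}, $s\ll k^\epsilon(\Delta/s^2+\det Y)$. Hence $s\ll k^\epsilon(\Delta^{1/3}+\det Y)$.
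\end{proof}

\subsection{The remaining region}

\begin{prop}\label{bulk}
If $\det Y\le k^{1/12}$, then $\widetilde F(Z)\ll k^{35/48+\epsilon}$.
\end{prop}

\begin{proof}
Split the integral \eqref{theta} at $v=V:=k^{1/4}$. In the part $v>V$ we integrate termwise. By \eqref{rho} the result is
\[
\ll k^{1/4}\sum_{Q(\ba)>0}\frac{|\rho(4Q)|}{Q^{3/4}}\Big(\frac Q{|p|^2}\Big)^{k/2}\frac{\Gamma(k,4\pi V|p|^2)}{\Gamma(k)},
\]
where $\Gamma(k,\cdot)$ is the incomplete gamma function. If $|p|^2>k/V$, the last factor is at most $e^{-5V|p|^2}$. If $|p|^2\le k/V$, then $(Q/|p|^2)^{k/2}\le e^{-Vq/2}$. So by Lemma \ref{slab} we may restrict to $|p|^2\le k^{3/4}$ and $q\le1$ with negligible error. Using \eqref{weyl}, and Lemma \ref{slab} in dyadic ranges, we obtain the bound
\[
k^{5/12+\epsilon}\sum_{0<Q\le k^{3/4},\ q\le1}Q^{-7/12}\ll k^{5/12+\epsilon}(k^{5/16}+\det Y)\ll k^{35/48+\epsilon}.
\]

In the part $v\le V$ we apply Cauchy--Schwarz, enlarge the domain to a rectangle, and use Parseval's identity in $u$. We have $\|h\|^2\asymp k^{1/2}(4\pi e/k)^k$ and $|p|^ke^{-2\pi v|p|^2}=(k/4\pi ev)^{k/2}w(4\pi v|p|^2/k)$. So the square of this part is
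\[
\ll k^{1/2}\int_{\sqrt3/2}^Vv^{1/2}\sum_{\Delta\in\mathbb Z}\Big(\sum_{4Q(\ba)=\Delta}w\Big(\frac{4\pi v|p|^2}k\Big)e^{-2\pi vq}\Big)^2dv .
\]
Up to a negligible error, $q\le(\log k)^2$ and $|4\pi v|p|^2/k-1|\le\eta$. These imply $|\pi v\Delta/k-1|\le2\eta$. Thus $k^{3/4}\ll\Delta\ll k$, and $v\asymp k/\Delta$ lies in an interval of length $O(\eta k/\Delta)$. Lemma \ref{slab} gives $\sum_{1\le\Delta\le x}M(\Delta)\ll k^\epsilon x$ for $x\gg k^{3/4}$. Together with Lemma \ref{jarnik}, this bounds the last display by
\[
k^{3/2+\epsilon}\sum_{k^{3/4}\ll\Delta\ll k}\frac{M(\Delta)^2}{\Delta^{3/2}}\ll k^{3/2+\epsilon}\,(k^{3/4})^{-1/6}\det Y\le k^{35/24+\epsilon}.\qedhere
\]
\end{proof}

\section{The sup-norm of an individual lift}

\begin{lem}\label{local}
We have $\max_T|b(T)|^2=\max_DX_D(f)$.
\end{lem}

\begin{proof}
Write $\Delta(T)=|D|j^2$ and $t=\mathbf c(T)$. Then $t\mid j$, and every such triple $(D,j,t)$ occurs. By \eqref{rhoL},
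\begin{equation}\label{xi}
b(T)=\rho(|D|)|D|^{-3/4}\xi(j,t),\qquad\xi(j,t)=j^{-3/2}\sum_{d\mid t}d^{1/2}\beta_D(j/d).
\end{equation}
We must show that $\max|\xi|=\kappa_D(f)$. The function $\xi$ is a product over primes, and for $a\ge1$
\begin{equation}\label{xibound}
|\xi(p^a,p^b)|\le p^{-a}\sum_{i=0}^ap^{-i/2}(i+1+ip^{-1/2})<p^{-a}\big(3+\tfrac94(a-1)\big),
\end{equation}
because the term $i=1$ is less than $2$ and each later term is less than $9/4$. So the local factor is less than $1$ in modulus unless $p^a\in\{2,4\}$.

Put $s=2^{-3/2}\lambda_f(2)$ and $y=s-\chi_D(2)/4$, so that $|s|<3/4$ and $|y|<1$. Then
\[
\xi(2,1)=y,\quad\xi(2,2)=y+\tfrac12,\quad\xi(4,1)=sy-\tfrac18,\quad\xi(4,2)=(s+\tfrac12)y-\tfrac18,\quad\xi(4,4)=(s+\tfrac12)y+\tfrac18 .
\]
In all cases $|\xi(4,\cdot)|\le\frac54|y|+\frac18$, and this is at most $y+\frac12$ if $y\ge0$. If $y<0$, then $s<1/4$ and $|\xi(4,\cdot)|<1$. Hence $\max|\xi|=\max(1,y+\frac12)=\kappa_D(f)$.
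\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $T$, take $Y=\frac k{4\pi}T^{-1}$, so that $W_Y(T)=1$. Integrating \eqref{FE} over $X$ against $e(-\tr TX)$ gives $\|F\|_\infty\ge A_k|b(T)|$.

Conversely, let $Y$ be reduced. If $N\le N_0$, Lemma \ref{spacing} shows that $|\widetilde F(Z)|\le A_k\max_T|b(T)|$ up to a negligible error. Since $N>k^{23/12}$ implies $\det Y\le k^{1/12}$, Propositions \ref{fourier} and \ref{bulk} give
\begin{equation}\label{away}
|\widetilde F(Z)|^2\ll k^{3/2-3/112+\epsilon}\ll k^{3/2-1/38}\qquad(N\ge N_0).
\end{equation}
The theorem follows from Lemma \ref{local}. The error in replacing $A_k^2$ by $3\pi^{-1/2}k^{3/2}$ is admissible, because $X_D(f)\ll k^{1/3+\epsilon}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{cubic} and \eqref{tail},
\[
\sum_f\max_DX_D(f)^3\ll k+k^\epsilon\sum_{|D|\le k^{1/3}}|D|^{-9/2}\,k|D|\ll k^{1+\epsilon}.
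\]
This gives the first assertion. The equivalence is immediate from Theorem \ref{main}.
\end{proof}

\section{Moments of central $L$-values}

Let $\sum^h$ denote summation over $f\in B_{2k-2}$ with the harmonic weights $\pi^2/((k-\frac32)L(1,\sym f))$. We regard $f$ as the point $(x_p)=(\lambda_f(p))$ of $\Omega=\prod_p[-2,2]$. Then $\lambda_f(n)$ is the value of a polynomial $\lambda(n)$ on $\Omega$. These polynomials are orthonormal for the product of the Sato--Tate measures, whose expectation we denote by $\E$. Put
\[
d\nu_D=\prod_p\Big(1-\frac{\chi_D(p)x_p}{\sqrt p}+\frac{\chi_D(p)^2}p\Big)^{-1}\frac{\sqrt{4-x_p^2}}{2\pi}\,dx_p .
\]
By orthonormality, $\nu_D$ is a probability measure with $\int\lambda(n)\,d\nu_D=\chi_D(n)n^{-1/2}$.

The root number of $f\otimes\chi_D$ is $+1$, so the approximate functional equation \cite[\S5.2]{IK} reads
\begin{equation}\label{afe}
L_D(f)=2\sum_n\frac{\lambda_f(n)\chi_D(n)}{\sqrt n}V\Big(\frac n{|D|}\Big),\qquad V(y)=\frac1{2\pi i}\int_{(1)}\gamma(s)y^{-s}\frac{ds}s,
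\end{equation}
where $\gamma(s)=(2\pi)^{-s}e^{s^2}\Gamma(k-1+s)/\Gamma(k-1)$. We have $V(y)=1+O_A((y/k)^A)$, and $V(y),\,yV'(y)\ll_A(1+y/k)^{-A}$. The next lemma is standard (cf.\ \cite[Lemma 3]{Blo}).

\begin{lem}\label{first}
If $l|D|\le k^{1/2}$, then up to negligible errors
\[
\sumh_f\lambda_f(l)=\E\lambda(l),\qquad\sumh_f\lambda_f(l)L_D(f)=2\int\lambda(l)\,d\nu_D .
\]
\end{lem}

\begin{proof}
Truncate \eqref{afe} at $n\le k^{1.1}|D|$ and apply Petersson's formula. The Bessel functions have argument $O(k^{0.8}/c)$. Since $|J_\nu(x)|\le(ex/2\nu)^\nu$, only the diagonal matters.
\end{proof}

\begin{lem}\label{second}
There is an absolute $\epsilon_0>0$ such that, for $l,|D|,|D'|\le k^{\epsilon_0}$,
\[
\sumh_f\lambda_f(l)L_D(f)L_{D'}(f)=4\sum_n\frac{\chi_{D'}(n)}{\sqrt n}V\Big(\frac n{|D'|}\Big)\int\lambda(l)\lambda(n)\,d\nu_D+O(k^{-1/5}).
\]
\end{lem}

\begin{proof}
Put $\nu=k-3/2$. Kohnen's Petersson formula for the plus space \cite[Proposition 4]{Koh} states that
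\[
\frac{\Gamma(\nu)}{4(4\pi\sqrt{mn})^\nu}\sum_g\frac{c_g(m)\overline{c_g(n)}}{\langle g,g\rangle}=\delta_{m,n}+\sum_{c\ge1}K_c(m,n)J_\nu\Big(\frac{\pi\sqrt{mn}}c\Big)
\]
for $m,n\equiv0,3\pmod4$. Here $g$ runs over an orthogonal basis, and the normalised Kloosterman sum $K_c(m,n)$ is $O(1)$ and has period $4c$ in $m$. Take $m=|D|j^2$ and $n=|D|$. By \eqref{KZ} the left side is $\frac12\sum^hL_D(f)\beta_D(j)$. Since $\lambda_f(n)=\sum_{aj=n}\chi_D(a)a^{-1/2}\beta_D(j)$, we get the exact formula
\[
\sumh_f\lambda_f(n)L_D(f)=2\int\lambda(n)\,d\nu_D+2\sum_{aj=n}\frac{\chi_D(a)}{\sqrt a}\sum_cK_c(|D|j^2,|D|)J_\nu\Big(\frac{\pi|D|j}c\Big).
\]
Expand $L_{D'}(f)$ by \eqref{afe}, and use $\lambda(l)\lambda(n)=\sum_{d\mid(l,n)}\lambda(ln/d^2)$. The first term of the exact formula gives the main term.

In the second term $aj=ln/d^2$. Up to a negligible error, $n\le k^{1+2\epsilon_0}$ and $j\ge ck^{1-2\epsilon_0}$, so $a,c,d\le k^{5\epsilon_0}$. Fix $a,c,d$, and put $b=\pi|D|/c$, so that $b+b^{-1}\le k^{O(\epsilon_0)}$. As a function of $j$, the coefficient of $J_\nu(bj)$ is a bounded function of period $k^{O(\epsilon_0)}$, times a weight whose size and total variation are $O(k^{-1/2+O(\epsilon_0)})$. By finite Fourier expansion and partial summation, it suffices to prove
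\begin{equation}\label{bessel}
\sum_{j\in I}e(\alpha j)J_\nu(bj)\ll k^{1/4+O(\epsilon_0)}
\end{equation}
for real $\alpha$ and intervals $I\subset[1,k^{1+3\epsilon_0}]$.

Schl\"afli's formula gives $J_\nu(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(x\sin\theta-\nu\theta)}d\theta+O(1/\nu)$ for $x>0$. Let $x=bj$. On each of the two intervals where $|\cos\theta|\le k^{-1/4}$, the derivative of the phase is monotone and of modulus at least $\nu/2$. These intervals therefore contribute $O(1/\nu)$ for each $j$. On the remaining set we sum over $j$ first and substitute $t=\sin\theta$. With $\|\cdot\|$ the distance to $\mathbb Z$, this gives
\[
\ll k^{1/4}\int_{-1}^1\min\big(k^2,\|\alpha+bt/2\pi\|^{-1}\big)dt\ll k^{1/4}(1+b^{-1})\log k ,
\]
which proves \eqref{bessel}.
\end{proof}

\section{Sup-norms on average}

Here we prove Theorem \ref{average}. The function $\mathcal E=\prod_p(1-x_pp^{-3/2}+p^{-3})$ is continuous on $\Omega$, and its value at $f$ is $1/L(3/2,f)$. Since $L_D(f)\ge0$, Lemma \ref{first} and the Stone--Weierstrass theorem give
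\begin{equation}\label{limit}
\lim_{k\to\infty}\frac1k\sum_f\frac{L_D(f)\varphi(f)}{L(1,\sym f)}=\frac2{\pi^2}\int\varphi\,d\nu_D
\end{equation}
for fixed $D$ and continuous $\varphi$. Lemma \ref{first} also gives the uniform bound
\begin{equation}\label{uniform}
\sum_fX_D(f)\ll k|D|^{-3/2}\qquad(|D|\le k^{1/3}).
\end{equation}

\subsection{The supremum outside the sum}
Write $b_f(T)$ for $b(T)$. At $Y=\frac k{4\pi}T^{-1}$, the mean over $X$ of $\sum_f|\widetilde F_f(Z)|^2$ is at least $A_k^2\sum_f|b_f(T)|^2$. Together with Lemma \ref{spacing} and \eqref{away}, this shows that
\[
\sup(\SK)=A_k^2\sup_T\sum_f|b_f(T)|^2+O(k^{5/2-1/38}).
\]
By \eqref{xi}, \eqref{xibound}, \eqref{uniform} and \eqref{tail}, we have $k^{-1}\sum_f|b_f(T)|^2\ll j^{-1}|D|^{-3/2}+k^{-1/20}$. So we may interchange $\sup_T$ and the limit in $k$. For fixed $T$, \eqref{limit} gives
\[
\frac1k\sum_f|b_f(T)|^2\to\frac2{\pi^2}|D|^{-3/2}\int\xi(j,t)^2\mathcal E\,d\nu_D .
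\]

We claim that the integral is at most its value for $j=1$, namely
\[
E(D)=\prod_p(1-\chi_D(p)p^{-2}+p^{-3}).
\]
It factors over primes, so by \eqref{xibound} only $p^a\in\{2,4\}$ needs attention. Under $\nu_D$, the variable $y$ in the proof of Lemma \ref{local} has mean $0$ and variance $1/8$. The formulae given there show that the factor of $\xi$ at $2$ has mean square at most $3/8$. The factor of $\mathcal E$ at $2$ is at most $2$. So the local integral is at most $3/4$, while the factor of $E(D)$ at $2$ is at least $7/8$. This proves the claim.

Finally, $E(-3)\ge\frac{11}8\cdot\frac{28}{27}\cdot\frac9{\pi^2}>\frac54$, and $E(D)\le\prod_p(1+p^{-2})(1+p^{-3})<1.8$ for all $D$. Since $\frac54\cdot3^{-3/2}>1.8/8$, the maximum of $|D|^{-3/2}E(D)$ occurs at $D=-3$. This gives the constant $6\pi^{-5/2}3^{-3/2}E(-3)=C_0$.

\subsection{The supremum inside the sum}
Fix $D\ne D'$. Let $\mathcal P$ be a finite set of primes with $\chi_D(p)\chi_{D'}(p)=-1$, and put $\varphi=\exp(-\sum_{p\in\mathcal P}\chi_D(p)x_p/\sqrt p)$. Both $\int\varphi\,d\nu_D$ and $\int\varphi^{-1}d\nu_{D'}$ equal $\prod_{p\in\mathcal P}(1-\frac1{2p}+O(p^{-3/2}))$, which can be made arbitrarily small. Since
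\[
2(X_DX_{D'})^{1/2}\le X_D\varphi+X_{D'}\varphi^{-1},
\]
\eqref{limit} gives $\sum_f(X_D(f)X_{D'}(f))^{1/2}=o(k)$.

For any finite set of discriminants, $0\le\sum_DX_D-\max_DX_D\le\sum_{D\ne D'}(X_DX_{D'})^{1/2}$. By \eqref{uniform} and \eqref{tail}, discarding all $|D|>B$ changes $\sum_f\max_DX_D(f)$ by $O(kB^{-1/2}+k^{19/20})$. Let $k\to\infty$ and then $B\to\infty$. Theorem \ref{main} and \eqref{limit} give the second formula of Theorem \ref{average}, with
\begin{equation}\label{C1}
C_1=\frac6{\pi^{5/2}}\sum_D|D|^{-3/2}\int\kappa_D^2\,\mathcal E\,d\nu_D .
\end{equation}

\section{The size of a typical lift}

Here we prove Theorem \ref{typical}. ``Almost all'' will mean all $f$ outside a set of harmonic measure $o(1)$. Lemma \ref{first} gives $\sum_fL(1,\sym f)^{-1}\ll k$. The harmonic second moment of $L(1,\sym f)$ is bounded (Lau and Wu \cite{LW}), that is, $\sum_fL(1,\sym f)\ll k$. By Cauchy--Schwarz, a set of harmonic measure $o(1)$ therefore has $o(k)$ elements. The same two bounds give $L(1,\sym f)=(\log k)^{o(1)}$ with $o(k)$ exceptions. So by Theorem \ref{main} it suffices to prove, for each small fixed $\delta>0$ and almost all $f$, that
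\begin{equation}\label{goal}
\max_D|D|^{-3/2}L_D(f)=(\log k)^{-1/6+O(\delta)}.
\end{equation}
Constants multiplying $\delta$ are absolute; other implied constants may depend on $\delta$.

By Lemma \ref{first}, the sum of $|D|^{-3/2}L_D(f)$ over $\log k<|D|\le k^{1/3}$ has harmonic mean $O((\log k)^{-1/2})$. In view of \eqref{tail}, we may assume from now on that $|D|\le\log k$.

\subsection{Short polynomials}
Put
\[
H=\log\log k,\qquad K=\lceil H^4\rceil,\qquad z=k^{1/H^5},\qquad z_0=\exp\big((\log k)^{\delta^2}\big),
\]
and $\sigma^2=\sum_{z_0<p\le z}1/p=(1-\delta^2+o(1))H$. Define on $\Omega$
\[
P_D=\sum_{z_0<p\le z}\frac{\chi_D(p)x_p}{\sqrt p},\quad P_D^0=\sum_{p\le z_0}\frac{\chi_D(p)x_p}{\sqrt p},\quad\Lambda_D(s)=\prod_{p\le z}\Big(1-\frac{\chi_D(p)x_p}{p^{1/2+s}}+\frac{\chi_D(p)^2}{p^{1+2s}}\Big)^{-1}.
\]
Call a polynomial $R$ in $(x_p)_{p\le z}$ \emph{short} if it has degree at most $2K$ and $\E|R|^2\le e^{O(H^3)}$. It is then a combination of the $\lambda(l)$ with $l\le z^{2K}=k^{o(1)}$, with coefficients at most $k^{o(1)}$. So Lemma \ref{first} gives
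\begin{equation}\label{transfer}
\sumh_fR=\E R+O(k^{-1}),\qquad\sumh_fRL_D=2\E[R\Lambda_D(0)]+O(k^{-1}).
\end{equation}
The moments of the Sato--Tate measure are at most those of a standard Gaussian. Hence for real $a_p$,
\begin{equation}\label{gauss}
\E\exp\Big(\sum a_px_p\Big)\le\exp\Big(\frac12\sum a_p^2\Big),\qquad\E\Big(\sum a_px_p\Big)^{2r}\le\Big(r\sum a_p^2\Big)^r.
\end{equation}

Let $\mathcal G$ be the set of $f$ such that $|\sum_{p\le z}(x_p^2-1)/p|\le\delta H$, and $|P_D|\le2H$, $|P_D^0|\le2\delta H$ for all $|D|\le\log k$. The first sum has bounded mean square. By \eqref{transfer} and \eqref{gauss} with $r=\lceil H\rceil$, each of the other $O(e^H)$ conditions fails on a set of measure $O(3^{-H})$. So almost all $f$ lie in $\mathcal G$. Expanding the logarithm gives
\begin{equation}\label{euler}
\Lambda_D(0)^{-1}=e^{-P_D}(\log k)^{1/2+O(\delta)}\qquad\text{on }\mathcal G.
\end{equation}

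Let $U$ be an entire function of $x=(x_p)_{p\le z}$, real on $\Omega$, such that
\begin{equation}\label{growth}
\max_{|t|=2}|U(tx)|\le\exp\big(O(H(H+|P_D|+|P_D^0|))\big)\qquad\text{on }\Omega .
\end{equation}
Let $U^*$ be its Taylor polynomial of degree $K$. By Cauchy's estimate, $|U-U^*|$ is at most $2^{-K}$ times the left side of \eqref{growth}. By \eqref{gauss}, for fixed $r$ the right side of \eqref{growth} has norm $e^{O(H^3)}$ in $L^r(\E)$. Therefore
\begin{equation}\label{approx}
U-U^*=O(e^{-K/2})\qquad\text{in each fixed }L^r(\E),\text{ and uniformly on }\mathcal G.
\end{equation}
In particular $U^*$, and the product of two such polynomials, are short.

\subsection{Upper bound}
Take $U=e^{tP_D/2}$ with $-1\le t\le1$. Then $(U^*)^2$ is non-negative everywhere, and at least $\frac12e^{tP_D}$ on $\mathcal G$. The factor of $\E[e^{tP_D}\Lambda_D(0)]$ at $p>z_0$ is $1+(t+t^2/2)/p+O(p^{-3/2})$, and the other factors are $1$. So \eqref{transfer} and \eqref{approx} give
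\begin{equation}\label{exp}
\sumh_{f\in\mathcal G}e^{tP_D}\ll e^{t^2\sigma^2/2},\qquad\sumh_{f\in\mathcal G}L_De^{tP_D}\ll e^{(t+t^2/2)\sigma^2}.
\end{equation}
Write $L_D^{2/3}=(L_De^{-P_D/3})^{2/3}(e^{2P_D/3})^{1/3}$ and apply H\"older's inequality. This yields
\[
\sumh_{f\in\mathcal G}\ \sum_{|D|\le\log k}\big(|D|^{-3/2}L_D\big)^{2/3}\ll He^{-\sigma^2/9}.
\]
The upper bound in \eqref{goal} follows by Markov's inequality.

\subsection{Lower bound}
We look for a discriminant with $P_D$ close to $t_0=2H/3$. Put
\[
\psi(t)=\frac1{2\sqrt\pi}\int_{-H}^He^{-y^2/4+iy(t-t_0)}dy,\qquad U_D=\Lambda_D(0)^{-1}\psi(P_D).
\]
We have $|\psi(t)|\le e^{H|\operatorname{Im}t|}$, and $\psi(t)=e^{-(t-t_0)^2}+O(e^{-H^2/4})$ for real $t$. The inequality $|1+\zeta|\le\exp(\operatorname{Re}\zeta+|\zeta|^2/2)$ shows that $U_D$ satisfies \eqref{growth}.

Write $\approx$ for equality up to $O_A((\log k)^{-A})$ for every $A$. Let $L_z(s,\chi)$ be the Dirichlet $L$-function with the Euler factors at $p\le z$ removed. For $D\ne D'$, the Siegel--Walfisz theorem gives $\sum_{z_0<p\le z}\chi_D\chi_{D'}(p)/p\approx0$ and $L_z(1,\chi_D\chi_{D'})\approx1$. Since $\E e^{iax_p}=\exp(-a^2/2+O(a^4))$ for small $a$, we get
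\[
\E e^{iyP_D+iy'P_{D'}}\approx e^{-\sigma^2(y^2+y'^2)/2}\qquad(|y|,|y'|\le H).
\]
Hence $\E\psi(P_D)\approx\varpi$ and $\E[\psi(P_D)\psi(P_{D'})]\approx\varpi^2$, where
\[
\varpi=(1+2\sigma^2)^{-1/2}\exp\big(-t_0^2/(1+2\sigma^2)\big)=(\log k)^{-2/9+O(\delta^2)}.
\]

\begin{lem}\label{mollified}
For $D\ne D'$ with $|D|,|D'|\le\log k$,
\[
\sumh_fL_DU_D^*\approx2\varpi,\qquad\sumh_fL_DU_D^*L_{D'}U_{D'}^*\approx4\varpi^2,\qquad\sumh_f(L_DU_D^*)^2\ll\varpi(\log k)^\delta .
\]
\end{lem}

\begin{proof}
The first formula follows from \eqref{transfer} and \eqref{approx}. For the others, allow $D=D'$ and let $R=U_D^*U_{D'}^*$. Lemma \ref{second} and the definition of $V$ give
\[
\sumh_fRL_DL_{D'}\approx\frac4{2\pi i}\int_{(1)}\E[R\Lambda_D(0)\Lambda_{D'}(s)]\,L_z(1+s,\chi_D\chi_{D'})\,|D'|^s\gamma(s)\frac{ds}s .
\]
Move the contour to $\operatorname{Re}s=-1/\log z$. There $|p^{-s}|\le e$ for $p\le z$. So $\Lambda_D(0)$ and $\Lambda_{D'}(s)$ have norm $e^{O(H)}$ in $L^4(\E)$, and $s^{-1}L_z(1+s,\chi_D\chi_{D'})\ll e^{O(H)}$. On the other hand $\gamma(s)\ll e^{-H^5-(\operatorname{Im}s)^2}$. The new integral is therefore $\approx0$.

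The residue at $s=0$ is an integral over $|s|=1/\log k$, where $\gamma(s)\ll1$. By \eqref{approx} we may replace $R$ by $U_DU_{D'}$ in it. The expectation then becomes
\[
\E\big[\psi(P_D)\psi(P_{D'})\Lambda_{D'}(s)/\Lambda_{D'}(0)\big].
\]
If $D\ne D'$, the pole is simple, and we obtain the second formula. If $D=D'$, the pole is double, and by Mertens' estimates the residue is
\[
\ll\frac1{\log z}\,\E\Big[\psi(P_D)^2\Big(\log k+\Big|\frac{\Lambda_D'}{\Lambda_D}(0)\Big|\Big)\Big].
\]
Here $\frac{\Lambda_D'}{\Lambda_D}(0)=-\sum_{p\le z}\chi_D(p)x_pp^{-1/2}\log p+O(\log z)$, which has norm $O_r(\log z)$ in $L^r(\E)$ by \eqref{gauss}. Also $|\psi(P_D)|\le1$ and $\E|\psi(P_D)|\ll\varpi$. By H\"older's inequality the residue is $O_r(H^5\varpi^{1-1/r})$. Take $r\ge1/\delta$.
\end{proof}

Let $\mathcal D$ be the set of $D$ with $|D|\le(\log k)^{2/9+2\delta}$, and let $J=\#\mathcal D$. For small $\delta$ we have $J\varpi\ge(\log k)^{3\delta/2}$. By Lemma \ref{mollified}, the sum $S=\sum_{D\in\mathcal D}L_DU_D^*$ satisfies
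\[
\sumh_f(S-2J\varpi)^2\ll J\varpi(\log k)^\delta=o\big((J\varpi)^2\big).
\]
So $S\ge J\varpi$ for almost all $f$.

On $\mathcal G$, \eqref{euler}, \eqref{approx} and the inequality $e^{-t-t^2}\ll e^{2t/3}$, applied with $t=P_D-t_0$, give
\[
U_D^*\ll(\log k)^{1/2+O(\delta)}e^{-t_0}e^{2(P_D-t_0)/3}=(\log k)^{-11/18+O(\delta)}e^{2P_D/3}.
\]
By \eqref{exp} and Markov's inequality, $\sum_{D\in\mathcal D}|U_D^*|\le J(\log k)^{-7/18+O(\delta)}$ for almost all $f$. Comparing this with the lower bound for $S$, we find for almost all $f$ a discriminant $D\in\mathcal D$ with
\[
L_D(f)\ge\varpi(\log k)^{7/18-O(\delta)}\ge(\log k)^{1/6-O(\delta)}.
\]
Since $|D|^{-3/2}\ge(\log k)^{-1/3-3\delta}$, this is the lower bound in \eqref{goal}. Theorem \ref{typical} follows. \qed

\end{document}
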